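\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{titlesec}
\usepackage{parskip}
\usepackage[hidelinks]{hyperref}

\titleformat{\section}[block]{\large\bfseries\filcenter}{\thesection.}{0.5em}{}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection.}{0.5em}{}[.]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\NN}{\mathbf{N}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\LL}{\mathcal{L}}
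\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\Id}{\mathrm{id}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vn}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\diam}{diam}

\title{\textbf{Locality of Fourier multiplier norms\\ and $L_p$-approximation without exactness}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
By a theorem of Junge and Ruan, the approximation property of a discrete group $\Gamma$ passes to the noncommutative $L_p$-spaces of its von Neumann algebra. We disprove the converse. There is a finitely generated group whose Cayley graph contains an expander, so that it is not even exact, and such that $L_p(\LL\Gamma)$ has the completely contractive approximation property for every $1<p<\infty$. A single sequence of finitely supported Fourier multipliers works for all these exponents and for arbitrary operator coefficients. The proof rests on a locality principle which is false for $p=\infty$: up to a factor $1+\varepsilon$, the completely bounded $L_p$-norm of a multiplier supported on $n$ points is determined by the relations of length at most $2L(n,p,\varepsilon)$ among those points. The same principle shows that $L_p$-approximation is generic among limits of hyperbolic groups, and it computes the norms of such multipliers on a residually finite group from Schur multipliers on its finite quotients.
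\end{abstract}

\section*{Introduction}

Approximation properties of a discrete group $\Gamma$ measure to what extent an operator can be recovered from its Fourier series. We begin by fixing the language needed for our main result. Let $\LL\Gamma$ be the von Neumann algebra generated by the left regular representation $\lambda$, with its canonical trace. A finitely supported function $m\colon\Gamma\to\CC$ defines the Fourier multiplier
\[
   T_m \colon \sum_{g\in\Gamma}\widehat{x}(g)\,\lambda_g \longmapsto \sum_{g\in\Gamma} m(g)\,\widehat{x}(g)\,\lambda_g .
\]
By a \emph{coefficient algebra} we mean a von Neumann algebra $\N$ with a normal faithful finite trace, and we put
\[
   \|m\|_{p,\N} = \big\| \Id\otimes T_m \colon L_p(\N\vn\LL\Gamma)\to L_p(\N\vn\LL\Gamma)\big\|,
   \qquad \|m\|_{(p)}=\sup_{\N}\|m\|_{p,\N}.
\]
The supremum over matrix algebras alone is the completely bounded norm of $T_m$ on $L_p(\LL\Gamma)$, see \cite{Pi98}. Recall that an operator space has the completely contractive approximation property (CCAP) when its identity is a point-norm limit of finite rank complete contractions. If $\Gamma$ comes with a finite generating set, a \emph{Fej\'er sequence} on $\Gamma$ will be a sequence of finitely supported functions $m_k\colon\Gamma\to\RR$, $k\ge1$, such that $m_k=1$ on the ball of radius $k$ and
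\begin{equation}\tag{F}\label{eq:Fejer}
   \|m_k\|_{(p)} < 1+\frac1k \qquad\text{whenever}\qquad \max\{p,p'\}\le 2k .
\end{equation}
A Fej\'er sequence gives the CCAP of $L_p(\LL\Gamma)$ for all $1<p<\infty$ at once.

\begin{ltheorem}\label{ThmA}
Let $(\Theta_i)_{i\ge1}$ be finite connected graphs of uniformly bounded degree with
\[
   \girth\Theta_i\to\infty \qquad\text{and}\qquad \sup_i \frac{\diam\Theta_i}{\girth\Theta_i}<\infty,
\]
none of which is a tree. There is a finitely generated group $\Gamma$ which admits a Fej\'er sequence and whose Cayley graph contains isometric copies of infinitely many $\Theta_i$. In particular, there is a finitely generated non-exact group $\Gamma$ such that $L_p(\LL\Gamma)$ has the CCAP for every $1<p<\infty$.
\end{ltheorem}

Thus Fourier series can be summed with the best possible constant at every exponent $1<p<\infty$, on a group which has none of the usual approximation properties at $p=\infty$. We now place this result in context and describe the two other theorems of the paper.

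\textbf{A. The converse of the Junge-Ruan theorem.}
At $p=\infty$ there is a classical chain of implications
\[
  \text{amenable}\ \Rightarrow\ \text{weakly amenable}\ \Rightarrow\ \text{AP}\ \Rightarrow\ \text{exact}\ \Rightarrow\ \text{coarsely embeddable in }\ell_2,
\]
where AP is the approximation property of Haagerup and Kraus \cite{HK94}. We refer to \cite{BO08} for these notions. In 2003, Junge and Ruan \cite{JR03} proved that AP gives the operator space approximation property (OAP) of $L_p(\LL\Gamma)$ for every $1<p<\infty$, and even the CCAP when $\LL\Gamma$ is QWEP. Later, Lafforgue and de la Salle \cite{LS11} showed that $L_p(\LL\,\SL_3(\ZZ))$ fails the OAP for $p>4$. Finite exponents have since become a standard tool in the study of higher rank lattices \cite{LS18,Sa26}.

These results leave open whether the finite exponents, taken together, detect AP. If they do not, one may still ask whether they detect exactness. The closest earlier work concerns lattices in $\SL_3$. They fail AP, and Lai and Liu \cite{LL26} have recently obtained positive approximation results for them in the range $4/3\le p\le4$. By \cite{LS11}, these groups say nothing about the question for larger $p$. To our knowledge, every group previously known to have the OAP in $L_p$ for all $1<p<\infty$ has AP.

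Theorem~\ref{ThmA} answers both questions in the negative. It shows that the CCAP for all these $p$ does not imply even the last property in the chain. The groups themselves are not new. They are Osajda's small cancellation versions \cite{Os20} of Gromov's monsters \cite{Gro03}, taken along a sparse subsequence of the given graphs.

\textbf{B. Multiplier norms are local.}
Let $(s_1,\dots,s_n)$ and $(t_1,\dots,t_n)$ be tuples in two discrete groups $\Gamma$ and $\Lambda$. We call them \emph{$L$-equivalent} if
\[
   s_{i_1}^{-1}s_{i_2}\cdots s_{i_{2\ell-1}}^{-1}s_{i_{2\ell}}=e
   \quad\Longleftrightarrow\quad
   t_{i_1}^{-1}t_{i_2}\cdots t_{i_{2\ell-1}}^{-1}t_{i_{2\ell}}=e
\]
for every $1\le\ell\le L$ and every choice of indices. For abelian groups this is Freiman isomorphism of order $L$.

\begin{ltheorem}\label{ThmB}
Given $n\ge1$, $1<p<\infty$ and $\varepsilon>0$, there is an integer $L=L(n,p,\varepsilon)$ with the following property. Let $(s_i)$ and $(t_i)$ be $L$-equivalent $n$-tuples of distinct elements of two discrete groups. Then, for all $c_1,\dots,c_n\in\CC$ and every coefficient algebra $\N$,
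\[
   \Big\|\sum_{i=1}^n c_i\,\delta_{t_i}\Big\|_{p,\N}\le(1+\varepsilon)\,\Big\|\sum_{i=1}^n c_i\,\delta_{s_i}\Big\|_{p,\N}.
\]
\end{ltheorem}

The main point is that $L$ does not depend on $\N$, and in particular not on the size of matrix coefficients. It is classical that the $L_p$-norm of a trigonometric polynomial only sees short relations when $p$ is an even integer. A multiplier norm, however, involves both $p$ and $p'$, which are never both even unless $p=2$. We handle general exponents by truncating the coefficients separately at each spectral level. The nearest result we know is Junge's Fubini theorem for ultraproducts of noncommutative $L_p$-spaces \cite{Ju04}, although our argument is direct and does not use it. Theorem~\ref{ThmB} is false for $p=\infty$, see Remark~\ref{RemInfty}. This is what leaves room for Theorem~\ref{ThmA}.

\textbf{C. Generic groups and finite quotients.}
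Let $\G_d$ be the compact space of marked groups on $d$ generators. Two points of $\G_d$ are close when the same words of length at most $R$ are trivial in both groups, for a large $R$. Theorem~\ref{ThmB} says that multiplier norms vary continuously on $\G_d$. This allows us to use category and sparse limit arguments of the kind developed by Champetier \cite{Ch00} and by Olshanskii, Osin and Sapir \cite{OOS09}. It also extends the transference theorem of Neuwirth and Ricard \cite{NR11} from amenable to residually finite groups, for finitely supported symbols, once the group is replaced by its finite quotients. Below, $H_m$ is the Schur multiplier with symbol $m(x^{-1}y)$ and $S_p$ is the Schatten $p$-class.

\begin{ltheorem}\label{ThmC}
The following statements hold.
\begin{enumerate}[label={\rm\textbf{(\roman*)}},ref={(\roman*)}]
\item\label{C1} \textbf{Genericity.} The marked groups admitting a Fej\'er sequence form a $G_\delta$ subset of $\G_d$ which contains all weakly amenable groups. In particular, they are comeagre in the closure of any family of hyperbolic groups.
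\item\label{C2} \textbf{Finite quotients.} Let $(N_k)$ be a decreasing sequence of finite index normal subgroups of a discrete group $\Gamma$, with trivial intersection. Let $m\colon\Gamma\to\CC$ be finitely supported and let $m^{[k]}$ be its pushforward to $\Gamma/N_k$. Then, for $1<p<\infty$,
\[
   \big\|T_m\colon L_p(\LL\Gamma)\to L_p(\LL\Gamma)\big\|_\cb
   =\lim_{k\to\infty}\big\|H_{m^{[k]}}\colon S_p(\Gamma/N_k)\to S_p(\Gamma/N_k)\big\|_\cb .
\]
\end{enumerate}
\end{ltheorem}

\section{Locality of multiplier norms}\label{Sect1}

\subsection{Fourier coefficients and distribution functions}
Fix a coefficient algebra $\N$. We write $\tau$ for its trace and also for the product trace on $\N\vn\LL\Gamma$. The Fourier coefficients of $x\in L_q(\N\vn\LL\Gamma)$ are $\widehat x(g)=\mathbf{E}_\N\big(x(1\otimes\lambda_g^*)\big)$, where $\mathbf{E}_\N$ is the trace preserving conditional expectation onto $\N$. Hence
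\begin{equation}\label{eq:coef}
   \|\widehat x(g)\|_q\le\|x\|_q .
\end{equation}
We use the duality bracket $\langle x,z\rangle=\tau(z^*x)$. When $z$ has finitely many nonzero coefficients,
\begin{equation}\label{eq:Parseval}
   \langle x,z\rangle=\sum_{g\in\Gamma}\tau\big(\widehat z(g)^*\,\widehat x(g)\big).
\end{equation}
If $m$ is real and finitely supported, $\Id\otimes T_m$ is its own adjoint for this bracket. Duality and complex interpolation then give, for $2\le p<\infty$,
\begin{equation}\label{eq:monotone}
   \|m\|_{(q)}\le\|m\|_{(p)}\qquad\text{for}\qquad p'\le q\le p .
\end{equation}

Let $d_x(s)=\tau\big(\mathbf 1_{(s,\infty)}(|x|)\big)$ be the distribution function of a bounded operator $x$. For every projection $f$ and every $s>0$ we have
\begin{equation}\label{eq:rank}
   d_{xf}(s)\le d_x(s)\le d_{xf}(s)+\tau(1-f).
\end{equation}
This follows from the basic inequalities for generalized singular numbers in \cite{FK86}. Indeed, multiplication by a contraction does not increase the distribution function, which gives the first inequality. For the second, apply $d_{a+b}(s)\le d_a(s)+d_b(0)$ to $a=xf$ and $b=x(1-f)$.

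\subsection{Norms from finitely many moments}
The next lemma is the analytic core of the paper.

\begin{lemma}\label{LemMoments}
Given $n\ge1$, $1\le q<\infty$ and $\varepsilon>0$, there is an integer $L$ with the following property. If $(s_i)$ and $(t_i)$ are $L$-equivalent $n$-tuples of distinct elements of two discrete groups, then
\[
   \Big\|\sum_{i=1}^n a_i\otimes\lambda_{s_i}\Big\|_q\le(1+\varepsilon)\Big\|\sum_{i=1}^n a_i\otimes\lambda_{t_i}\Big\|_q
\]
for every coefficient algebra $\N$ and all $a_1,\dots,a_n\in L_q(\N)$.
\end{lemma}

\begin{proof}
By density we may assume that $a_i\in\N$. Set
\[
   x=\sum_i a_i\otimes\lambda_{s_i},\qquad y=\sum_i a_i\otimes\lambda_{t_i},\qquad h=\Big(\sum_i a_i^*a_i\Big)^{\frac12}.
\]
The operator $h$ is the modulus of the column with entries $a_i$. The triangle inequality and \eqref{eq:coef} therefore give
\begin{equation}\label{eq:h}
   \|h\|_q\le\sum_i\|a_i\|_q\le n\,\|y\|_q .
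\end{equation}
Moreover, the operator inequality $|\sum_i b_i|^2\le n\sum_i|b_i|^2$ shows that
\begin{equation}\label{eq:dominate}
   x^*x\le n\,h^2\otimes1\qquad\text{and}\qquad y^*y\le n\,h^2\otimes 1 .
\end{equation}

\emph{Splitting into levels.} Let $\psi(u)=\min\{1,(u-1)_+\}$ and $\kappa=\int_0^\infty\psi(1/r)\,r^{q-1}\,dr$. This constant is finite, positive and depends only on $q$. For every bounded operator $z$,
\begin{equation}\label{eq:layer}
   \kappa\,\|z\|_q^q=\int_0^\infty\Psi_r(z)\,r^{q-1}\,dr,
   \qquad\text{where}\qquad
   \Psi_r(z):=\tau\big(\psi(|z|/r)\big)=\int_1^2 d_z(sr)\,ds .
\end{equation}
We will compare $\Psi_r(x)$ with $\Psi_r(y)$ for each $r>0$. Let $K\ge1$ and $\eta>0$ be parameters, to be chosen at the end in terms of $n,q,\varepsilon$ only.

\emph{Truncating the coefficients.} Define
\[
   f_r=\mathbf 1_{[0,Kr]}(h)\in\N,\qquad x_r=x\,(f_r\otimes1),\qquad y_r=y\,(f_r\otimes1).
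\]
By \eqref{eq:rank} and the last expression in \eqref{eq:layer},
\begin{equation}\label{eq:cut}
   |\Psi_r(x)-\Psi_r(x_r)|\le\tau(1-f_r)\qquad\text{and}\qquad|\Psi_r(y)-\Psi_r(y_r)|\le\tau(1-f_r).
\end{equation}
By \eqref{eq:dominate}, both $x_r^*x_r$ and $y_r^*y_r$ are dominated by $n\,h^2f_r\otimes1$. Fix an integer $j$ with $2j>q$. Then, for $z\in\{x_r,y_r\}$,
\begin{equation}\label{eq:bounded}
   \|z\|_\infty^2\le nK^2r^2\qquad\text{and}\qquad\tau\big(|z|^{2j}\big)\le n^j\,\tau\big(h^{2j}f_r\big).
\end{equation}

\emph{Polynomial approximation.} The function $w\mapsto\psi(\sqrt w)/w^j$ vanishes near $0$, so it is continuous on $[0,nK^2]$. By the Weierstrass theorem there is a real polynomial $P$, depending only on $n,j,K,\eta$, such that
\begin{equation}\label{eq:poly}
   \big|\psi(\sqrt w)-w^jP(w)\big|\le\eta\,w^j\qquad\text{for}\qquad 0\le w\le nK^2 .
\end{equation}
Let $L=j+\deg P$. Writing $b_i=a_if_r$, we have
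\[
   \tau\big((x_r^*x_r)^\ell\big)=\sum \tau\big(b_{i_1}^*b_{i_2}\cdots b_{i_{2\ell-1}}^*b_{i_{2\ell}}\big),
\]
where the sum runs over the indices with $s_{i_1}^{-1}s_{i_2}\cdots s_{i_{2\ell-1}}^{-1}s_{i_{2\ell}}=e$. The same formula holds for $y_r$, with the same $b_i$ and with $t_i$ in place of $s_i$. Since the tuples are $L$-equivalent, $x_r^*x_r$ and $y_r^*y_r$ have the same moments of orders $1,\dots,L$. Hence $w^jP(w)$ has the same trace when evaluated at $w=x_r^*x_r/r^2$ and at $w=y_r^*y_r/r^2$. From \eqref{eq:bounded} and \eqref{eq:poly} we obtain
\begin{equation}\label{eq:compare}
   |\Psi_r(x_r)-\Psi_r(y_r)|\le 2\eta\,n^j\,r^{-2j}\,\tau\big(h^{2j}f_r\big).
\end{equation}

\emph{Integrating over the levels.} Fubini's theorem, applied to the spectral measure of $h$, gives
\[
   \int_0^\infty\tau(1-f_r)\,r^{q-1}\,dr=\frac{\|h\|_q^q}{qK^q}
   \qquad\text{and}\qquad
   \int_0^\infty\tau\big(h^{2j}f_r\big)\,r^{q-1-2j}\,dr=\frac{K^{2j-q}}{2j-q}\,\|h\|_q^q .
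\]
Combining these with \eqref{eq:h}, \eqref{eq:layer}, \eqref{eq:cut} and \eqref{eq:compare}, we get
\[
   \Big|\,\|x\|_q^q-\|y\|_q^q\,\Big|\le\frac{2n^q}{\kappa}\Big(\frac1{qK^q}+\frac{\eta\,n^jK^{2j-q}}{2j-q}\Big)\,\|y\|_q^q .
\]
Choose first $K$ large and then $\eta$ small, so that the right hand side is at most $\varepsilon\|y\|_q^q$. These choices, and thus $P$ and $L$, depend only on $n,q,\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
Pick $\sigma>0$ with $(1+\sigma)^2\le1+\varepsilon$. Let $L$ be so large that Lemma~\ref{LemMoments} holds with error $\sigma$ for both $q=p$ and $q=p'$. Since $L$-equivalence is symmetric, the lemma may be applied in either direction. Let $\Gamma$ and $\Lambda$ be the groups containing $(s_i)$ and $(t_i)$, and put $m=\sum_ic_i\delta_{s_i}$ and $m'=\sum_ic_i\delta_{t_i}$.

Take $y\in L_p(\N\vn\LL\Lambda)$ with $\|y\|_p\le1$. For $b_1,\dots,b_n\in L_{p'}(\N)$, identity \eqref{eq:Parseval} and the lemma for $q=p'$ give
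\[
   \Big|\sum_i\tau\big(b_i^*\,\widehat y(t_i)\big)\Big|
   \le\Big\|\sum_ib_i\otimes\lambda_{t_i}\Big\|_{p'}
   \le(1+\sigma)\Big\|\sum_ib_i\otimes\lambda_{s_i}\Big\|_{p'} .
\]
Thus the sum on the left defines a conjugate-linear functional of norm at most $1+\sigma$ on a subspace of $L_{p'}(\N\vn\LL\Gamma)$. By the Hahn-Banach theorem, there is $x\in L_p(\N\vn\LL\Gamma)$ with
\[
   \|x\|_p\le1+\sigma\qquad\text{and}\qquad\widehat x(s_i)=\widehat y(t_i)\quad\text{for all } i.
\]
Now the lemma for $q=p$ yields
\[
   \|(\Id\otimes T_{m'})y\|_p=\Big\|\sum_ic_i\,\widehat x(s_i)\otimes\lambda_{t_i}\Big\|_p
   \le(1+\sigma)\,\|(\Id\otimes T_m)x\|_p\le(1+\sigma)^2\,\|m\|_{p,\N}. \qedhere
\]
\end{proof}

\begin{remark}\label{RemInfty}
Theorem~\ref{ThmB} fails for $p=\infty$, already for $\N=\CC$. Let $m$ be a real function on a finite group $Q$. Composing $T_m$ with the trivial representation shows that its norm on $\LL Q$ is at least $\|\sum_gm(g)\lambda_g\|_1$. Now approximate the free group $\FF_2$ by its finite quotients. If Theorem~\ref{ThmB} held for $p=\infty$, then Lemma~\ref{LemMoments} for $q=1$ would bound the Fourier algebra norm of every real finitely supported function on $\FF_2$ by its multiplier norm on $\LL\FF_2$. This is impossible, because $\FF_2$ is weakly amenable but not amenable.
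\end{remark}

\section{Non-exact groups with Fej\'er sequences}\label{Sect2}

\subsection{Approximation with constant one}
A group is weakly amenable if there are finitely supported functions converging pointwise to $1$ whose Fourier multipliers on $\LL\Gamma$ are uniformly completely bounded. Ozawa \cite{Oz08} proved that every hyperbolic group has this property, but the bound depends on the group. To pass to limits of groups we must remove this dependence at finite exponents. For QWEP algebras this is done in \cite{JR03}. We cannot assume QWEP here, so we give a direct proof. It is based on averaging cutoffs over many scales, a familiar device which also appears in \cite{LL26}.

\begin{proposition}\label{PropOne}
Let $\Gamma$ be a weakly amenable discrete group, $E\subset\Gamma$ a finite set, $p\ge2$ an even integer and $\varepsilon>0$. There is a finitely supported $m\colon\Gamma\to\RR$ such that $m=1$ on $E$ and $\|m\|_{(p)}<1+\varepsilon$.
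\end{proposition}

\begin{proof}
There is a constant $C$ such that every finite subset of $\Gamma$ admits a real finitely supported function $\phi$, equal to $1$ on that set, with $\|T_\phi\colon\LL\Gamma\to\LL\Gamma\|_\cb\le C$. Indeed, take real parts of the functions given by weak amenability, which does not increase the cb-norm at $p=\infty$. Then correct them on the finite set by a function of $\ell_1$-norm at most $1$. Note that $|\phi|\le C$, and that $\|\phi\|_{\infty,\N}\le C$ for every $\N$.

Choose such functions $\phi_0,\dots,\phi_J$ inductively, with supports $F_0,\dots,F_J$, so that $\phi_0=1$ on $E$ and
\begin{equation}\label{eq:nested}
   \phi_{j+1}=1\qquad\text{on}\qquad F_j\,(F_j^{-1}F_j)^{\frac p2-1}\supset F_j .
\end{equation}
Given $x\in L_p(\N\vn\LL\Gamma)$, set $y_j=(\Id\otimes T_{\phi_j})x$ and $z_j=y_j(y_j^*y_j)^{\frac p2-1}$. Then
\[
   \langle y_j,z_j\rangle=\|y_j\|_p^p\qquad\text{and}\qquad\|z_j\|_{p'}=\|y_j\|_p^{p-1}.
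\]
For $j<J$, the Fourier coefficients of $z_j$ are supported by the set in \eqref{eq:nested}, so $\langle x-y_{j+1},z_j\rangle=0$. It follows that $\|y_j\|_p^p=\langle x-(y_{j+1}-y_j),z_j\rangle$, and H\"older's inequality gives
\begin{equation}\label{eq:step}
   \|y_j\|_p\le\|x\|_p+\|y_{j+1}-y_j\|_p .
\end{equation}

Next, $\phi_{j+1}-\phi_j$ is bounded by $2C$ and supported in $F_{j+1}\setminus F_{j-1}$, where $F_{-1}=\emptyset$. Each element of $\Gamma$ lies in at most two of these sets. Therefore the linear map $x\mapsto(y_{j+1}-y_j)_{0\le j<J}$ has norm at most $2\sqrt2\,C$ from $L_2$ to $\ell_2(L_2)$. It has norm at most $2C$ from $L_\infty$ to $\ell_\infty(L_\infty)$. By interpolation,
\begin{equation}\label{eq:increments}
   \Big(\sum_{j=0}^{J-1}\|y_{j+1}-y_j\|_p^p\Big)^{\frac1p}\le3C\,\|x\|_p .
\end{equation}
Let $m=\frac1J\sum_{j=0}^{J-1}\phi_j$, which equals $1$ on $E$. Averaging \eqref{eq:step} over $j$ and using \eqref{eq:increments}, we find
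\[
   \|(\Id\otimes T_m)x\|_p\le\big(1+3CJ^{-\frac1p}\big)\,\|x\|_p .
\]
The constant is independent of $\N$, and it suffices to take $J$ large.
\end{proof}

\subsection{Genericity}
We now combine the two results above.

\begin{proof}[Proof of Theorem \ref{ThmC}\ref{C1}]
Let $U_k\subset\G_d$ consist of the groups which carry a real finitely supported function $m$, equal to $1$ on the ball of radius $k$, with $\|m\|_{(2k)}<1+\frac1k$. By \eqref{eq:monotone}, a marked group admits a Fej\'er sequence exactly when it belongs to $\bigcap_kU_k$. Proposition~\ref{PropOne} shows that weakly amenable groups lie in this intersection.

Let us prove that $U_k$ is open. Take $\Gamma\in U_k$ and a corresponding function $m=\sum_{i=1}^nc_i\delta_{s_i}$, with the $s_i$ distinct. Represent each $s_i$ by a word $w_i$ in the generators, and let $R\ge k$ bound the lengths of these words. Choose $\varepsilon>0$ with $(1+\varepsilon)\|m\|_{(2k)}<1+\frac1k$, and let $L=L(n,2k,\varepsilon)\ge1$ be given by Theorem~\ref{ThmB}.

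Suppose that $\Lambda\in\G_d$ has the same trivial words of length at most $2LR$ as $\Gamma$. Let $t_i\in\Lambda$ be represented by $w_i$. Then the $t_i$ are distinct and the tuples $(s_i)$ and $(t_i)$ are $L$-equivalent. Hence $m'=\sum_ic_i\delta_{t_i}$ satisfies $\|m'\|_{(2k)}<1+\frac1k$. Finally, each word $w$ of length at most $k$ is equal in $\Gamma$ to some $w_i$ with $c_i=1$. The relation $w^{-1}w_i=e$ also holds in $\Lambda$. Thus $m'=1$ on the ball of radius $k$ and $\Lambda\in U_k$.

For the last assertion, hyperbolic groups are weakly amenable by \cite{Oz08}. So $\bigcap_kU_k$ meets the closure of any family of hyperbolic groups in a dense $G_\delta$ subset of that closure.
\end{proof}

\subsection{Graphical small cancellation}
Consider a labelling of the oriented edges of graphs $\Theta_i$ by a finite alphabet $S$ and its formal inverses. For a set $I$ of indices, let
\[
   \Gamma_I=\big\langle\, S \ \big|\ \text{labels of the closed paths in }\Theta_i,\ i\in I\,\big\rangle .
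\]
We collect the known facts that we need about these groups.

\begin{theorem}[\cite{Ol06,Gru15,GS18,Os20}]\label{ThmSC}
Let $(\Theta_i)$ be as in Theorem~\ref{ThmA}. After passing to a subsequence, there is a labelling by a finite alphabet $S$ such that the following holds for every set of indices $I$.
\begin{enumerate}[label={\rm\textbf{(\alph*)}},ref={(\alph*)}]
\item\label{SCa} If $I$ is finite, then $\Gamma_I$ is hyperbolic.
\item\label{SCb} For each $i\in I$, the graph $\Theta_i$ embeds isometrically in the Cayley graph of $(\Gamma_I,S)$.
\item\label{SCc} Let $w$ be a nonempty cyclically reduced word which is trivial in $\Gamma_I$. Then some cyclic permutation of $w$ has a subword which labels more than half of a simple closed path in some $\Theta_i$ with $i\in I$.
\end{enumerate}
\end{theorem}

Osajda \cite[Theorem 1]{Os20} constructs a labelling with the graphical $C'(\theta)$ small cancellation condition for any given $\theta>0$, and we may take $\theta=1/24$. This condition passes to every subfamily of the graphs. Properties \ref{SCa}--\ref{SCc} are the standard consequences of the graphical $C'(1/6)$ condition. They go back to Gromov \cite{Gro03} and Ollivier \cite{Ol06}. For components of varying girth, see \cite{Gru15} for \ref{SCa} and \cite{GS18} for \ref{SCb}. Property \ref{SCc} is Greendlinger's lemma, applied to the diagrams given by the graphical van Kampen lemma of \cite{Gru15}.

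\begin{lemma}\label{LemCont}
Let $d=|S|$. The map $I\mapsto\Gamma_I$ is continuous from $\{0,1\}^{\NN}$ to $\G_d$.
\end{lemma}

\begin{proof}
The set $D_R=\{i:\girth\Theta_i<2R\}$ is finite for every $R$. It is therefore enough to show that a word $w$ of length at most $R$ which is trivial in $\Gamma_I$ is already trivial in $\Gamma_{I\cap D_R}$. We argue by induction on the length of $w$, and we may assume that $w$ is nonempty and cyclically reduced. By \ref{SCc}, a cyclic permutation of $w$ has a subword $u$ such that $uv$ labels a simple closed path in some $\Theta_i$, with $i\in I$ and $|v|<|u|$. This path has length less than $2R$, so $i\in D_R$. Replacing $u$ by $v^{-1}$ produces a shorter word which is conjugate to $w$ in $\Gamma_{I\cap D_R}$, and hence trivial in $\Gamma_I$. The induction hypothesis applies to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Let $\mathcal I\subset\{0,1\}^{\NN}$ be the family of those $I$ for which $\Gamma_I$ admits a Fej\'er sequence. It is a $G_\delta$ set by Theorem~\ref{ThmC}\ref{C1} and Lemma~\ref{LemCont}. By \ref{SCa} and the weak amenability of hyperbolic groups it contains every finite $I$, so it is dense. The infinite subsets of $\NN$ form another dense $G_\delta$ set. By Baire's theorem, $\mathcal I$ contains an infinite set $I$. In view of \ref{SCb}, the group $\Gamma=\Gamma_I$ satisfies the first assertion.

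Let $(m_k)$ be a Fej\'er sequence on $\Gamma$ and fix $1<p<\infty$. For large $k$, the maps $\frac{k}{k+1}T_{m_k}$ are finite rank complete contractions on $L_p(\LL\Gamma)$. They converge to the identity on trigonometric polynomials, which are dense, and hence on the whole space. Thus $L_p(\LL\Gamma)$ has the CCAP.

Finally, take for $(\Theta_i)$ the Ramanujan graphs of a fixed degree constructed in \cite{LPS88}. Their girths and diameters are both comparable to $\log|\Theta_i|$, so they satisfy our hypotheses. Then $\Gamma$ contains an expander isometrically and does not embed coarsely in a Hilbert space. In particular, $\Gamma$ is not exact and fails AP, see \cite[Chapters 5 and 12]{BO08}.
\end{proof}

\begin{remark}
The freedom in the coefficient algebra gives a Fej\'er theorem for crossed products. Let the group $\Gamma$ of Theorem~\ref{ThmA} act on a coefficient algebra $\M$, preserving the trace, and put $\N=\M\rtimes\Gamma$. The map $au_g\mapsto au_g\otimes\lambda_g$ extends to a trace preserving embedding of $\N$ into $\N\vn\LL\Gamma$. It intertwines the map $au_g\mapsto m_k(g)\,au_g$ with $\Id\otimes T_{m_k}$. Consequently, if $x\in L_p(\M\rtimes\Gamma)$ has Fourier series $\sum_gx_gu_g$ and $1<p<\infty$, then
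\[
   \lim_{k\to\infty}\Big\|\sum_{g\in\Gamma}m_k(g)\,x_g\,u_g-x\Big\|_p=0 .
\]
The summation method depends neither on the action nor on $p$.
\end{remark}

\section{Schur multipliers on finite quotients}\label{Sect3}

The theorem of Neuwirth and Ricard \cite{NR11} states that $T_m$ on $L_p(\LL Q)$ and $H_m$ on $S_p(Q)$ have the same cb-norm when $Q$ is an amenable discrete group. We only need it for finite groups.

\begin{proof}[Proof of Theorem \ref{ThmC}\ref{C2}]
Let $s_1,\dots,s_n$ enumerate the support of $m$ and fix $L\ge1$. There are finitely many products $s_{i_1}^{-1}s_{i_2}\cdots s_{i_{2\ell}}$ with $\ell\le L$. When $k$ is large, $N_k$ contains none of the nontrivial ones. For such $k$, the images of the $s_i$ in $\Gamma/N_k$ are distinct and form a tuple which is $L$-equivalent to $(s_i)$. Apply Theorem~\ref{ThmB} in both directions and take the supremum over matrix algebras $\N$. This shows that the cb-norm of $T_{m^{[k]}}$ on $L_p(\LL(\Gamma/N_k))$ converges to that of $T_m$ on $L_p(\LL\Gamma)$. The conclusion follows from \cite{NR11}.
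\end{proof}

\begin{remark}
This gives a counterpart of Theorem~\ref{ThmA} for expander graphs which needs no small cancellation. Let $\Gamma$ be finitely generated, residually finite and weakly amenable. Let $X$ be the coarse disjoint union of the Cayley graphs of the quotients $\Gamma/N_k$. Given $R$, $\varepsilon>0$ and $1<p<\infty$, Proposition~\ref{PropOne} and \eqref{eq:monotone} provide a finitely supported $m$, equal to $1$ on the ball of radius $R$, with $\|m\|_{(p)}<1+\varepsilon$. Consider the block diagonal symbol on $X\times X$ which equals $1$ on the union of the first $k_0$ graphs and equals $m^{[k]}(x^{-1}y)$ on each later graph. For $k_0$ large, it has finite propagation and equals $1$ whenever $d(x,y)\le R$. By Theorem~\ref{ThmC}\ref{C2}, its cb-norm on $S_p(X)$ is at most $1+\varepsilon$. For $\Gamma=\FF_2$, the space $X$ can be an expander.
\end{remark}

\section{Some open problems}

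\subsection{Finitely presented and exact examples}
The groups in Theorem~\ref{ThmA} are infinitely presented, and they fail AP because they are not exact. Our argument does not decide whether either feature is necessary.

\begin{problem}
Is there a finitely presented group without AP such that $L_p(\LL\Gamma)$ has the CCAP for every $1<p<\infty$? Is there an exact one?
\end{problem}

\subsection{The radius of locality}
The integer $L(n,p,\varepsilon)$ in Theorem~\ref{ThmB} comes from a polynomial approximation on an interval whose length grows with $n$. For this reason we can only treat very sparse families of relator graphs. If $L$ were independent of $n$, a multiplier supported in a ball of radius $R$ would be controlled by the relations of length $O_{p,\varepsilon}(R)$.

\begin{problem}
How does the optimal $L(n,p,\varepsilon)$ depend on $n$? Does $\Gamma_I$ admit a Fej\'er sequence for every set of indices $I$?
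\end{problem}

\begin{thebibliography}{OOS09}\small

\bibitem[BO08]{BO08} N.~P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem[Ch00]{Ch00} C. Champetier, L'espace des groupes de type fini, Topology \textbf{39} (2000), 657--680.

\bibitem[FK86]{FK86} T. Fack and H. Kosaki, Generalized $s$-numbers of $\tau$-measurable operators, Pacific J. Math. \textbf{123} (1986), 269--300.

\bibitem[Gro03]{Gro03} M. Gromov, Random walk in random groups, Geom. Funct. Anal. \textbf{13} (2003), 73--146.

\bibitem[Gru15]{Gru15} D. Gruber, Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations, Trans. Amer. Math. Soc. \textbf{367} (2015), 2051--2078.

\bibitem[GS18]{GS18} D. Gruber and A. Sisto, Infinitely presented graphical small cancellation groups are acylindrically hyperbolic, Ann. Inst. Fourier \textbf{68} (2018), 2501--2552.

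\bibitem[HK94]{HK94} U. Haagerup and J. Kraus, Approximation properties for group $C^*$-algebras and group von Neumann algebras, Trans. Amer. Math. Soc. \textbf{344} (1994), 667--699.

\bibitem[Ju04]{Ju04} M. Junge, Fubini's theorem for ultraproducts of noncommutative $L_p$-spaces, Canad. J. Math. \textbf{56} (2004), 983--1021.

\bibitem[JR03]{JR03} M. Junge and Z.-J. Ruan, Approximation properties for noncommutative $L_p$-spaces associated with discrete groups, Duke Math. J. \textbf{117} (2003), 313--341.

\bibitem[LS18]{LS18} T. de Laat and M. de la Salle, Approximation properties for noncommutative $L^p$-spaces of high rank lattices and nonembeddability of expanders, J. Reine Angew. Math. \textbf{737} (2018), 49--69.

\bibitem[LS11]{LS11} V. Lafforgue and M. de la Salle, Noncommutative $L^p$-spaces without the completely bounded approximation property, Duke Math. J. \textbf{160} (2011), 71--116.

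\bibitem[LL26]{LL26} X. Lai and S. Liu, Sharp exponents for completely bounded Schur approximation on $\SL_3$ groups, arXiv:2612.13184 (2026).

\bibitem[LPS88]{LPS88} A. Lubotzky, R. Phillips and P. Sarnak, Ramanujan graphs, Combinatorica \textbf{8} (1988), 261--277.

\bibitem[NR11]{NR11} S. Neuwirth and \'E. Ricard, Transfer of Fourier multipliers into Schur multipliers and sumsets in a discrete group, Canad. J. Math. \textbf{63} (2011), 1161--1187.

\bibitem[Ol06]{Ol06} Y. Ollivier, On a small cancellation theorem of Gromov, Bull. Belg. Math. Soc. Simon Stevin \textbf{13} (2006), 75--89.

\bibitem[OOS09]{OOS09} A.~Yu. Olshanskii, D.~V. Osin and M.~V. Sapir, Lacunary hyperbolic groups, Geom. Topol. \textbf{13} (2009), 2051--2140.

\bibitem[Os20]{Os20} D. Osajda, Small cancellation labellings of some infinite graphs and applications, Acta Math. \textbf{225} (2020), 159--191.

\bibitem[Oz08]{Oz08} N. Ozawa, Weak amenability of hyperbolic groups, Groups Geom. Dyn. \textbf{2} (2008), 271--280.

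\bibitem[Pi98]{Pi98} G. Pisier, Non-commutative vector valued $L_p$-spaces and completely $p$-summing maps, Ast\'erisque \textbf{247} (1998).

\bibitem[Sa26]{Sa26} M. de la Salle, Kakeya conjecture and high-rank lattice von Neumann algebras, arXiv:2602.14623 (2026).

\end{thebibliography}

\end{document}
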